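\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\Cx}{\bC^{\times}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Spec}{Spec}
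\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\IC}{\mathrm{IC}}

\title{Koszul tilting bundles on Coulomb branches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Webster's tilting bundles on the resolved Coulomb branch of a good quiver gauge theory have Koszul endomorphism algebras.
This covers all minuscule resolutions of affine Grassmannian slices of types $A$, $D$ and $E$.
The result follows from a positivity theorem for the extended Coulomb branch category, which holds whether or not a resolution exists.
We prove positivity by applying the decomposition theorem to a space of quasimaps from $\bP^{1}$.
\end{abstract}

\maketitle

\section{Introduction}
All varieties are complex, and cohomology has complex coefficients.

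\subsection{Background}
Let $\widetilde{\cM}\to\cM=\Spec\cA$ be a conical symplectic resolution whose symplectic form has weight two.
A vector bundle $\cE$ on $\widetilde{\cM}$ is \emph{tilting} if it generates the derived category of coherent sheaves and $\Ext^{>0}(\cE,\cE)=0$.
Such bundles arise from quantization in positive characteristic \cite{Kal}.
The algebra $\End(\cE)$ is then a noncommutative resolution of $\cM$.

\begin{defn}[\cite{BGS}]
A grading $A=\bigoplus_{j\geq0}A_{j}$ is \emph{Koszul} if $A_{0}$ is semisimple and has a graded projective resolution whose $i$th term is generated in degree $i$.
\end{defn}

The algebra $\End(\cE)$ is expected to have a Koszul grading that extends the grading of $\cA$.
This expectation is part of the conjectural theory of canonical bases in equivariant K-theory, begun by Lusztig \cite{Lus} and extended to other symplectic resolutions by Hikita \cite{Hik}.
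Bezrukavnikov and Mirkovi\'c \cite{BM} proved it for Slodowy varieties.
It is also known for resolutions of symplectic quotient singularities \cite{BK} and for hypertoric varieties \cite{MW}.

The Coulomb branches of Braverman, Finkelberg and Nakajima \cite{BFN1} are another main source of symplectic resolutions.
They include the transversal slices in affine Grassmannians of types $A$, $D$ and $E$ \cite{BFN2}.
In type $A$ these are slices to nilpotent orbits \cite{MV}, but no such description is available for general slices of types $D$ and $E$.
Webster \cite{Web1,Web2} constructed tilting bundles on resolved Coulomb branches and identified their endomorphism algebras with convolution algebras.
In this paper we prove that these algebras are Koszul.

\subsection{Example}
Let $G=\GL_{2}$ act on $N=\Hom(\bC^{2},\bC^{4})$.
The Coulomb branch is a four-dimensional slice in the affine Grassmannian of $\SL_{2}$.
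Webster's bundle is a sum of bundles indexed by Iwahori-stable lattices in $N((z))$.
Let $L_{0}\supset L_{1}\supset zL_{0}$ be the standard chain of lattices in $(\bC^{2})^{*}((z))$, and put $M_{j}=L_{1}^{\oplus j}\oplus L_{0}^{\oplus(4-j)}$.
The finite simple reflection $s$ gives an endomorphism $r_{s}$ of $M_{j}$ of degree $2j-2$.

The natural grading is therefore not positive.
For $M_{0}$, the element $r_{s}$ belongs to a nil-Hecke algebra, which splits $M_{0}$ into two shifted copies of one summand.
For $M_{1}$, it is the correspondence defined by the exceptional curve of the blow-up of $\bC^{2}$.
Thus $r_{s}^{2}=-r_{s}$, and $M_{1}$ splits too.
If the curve had self-intersection zero, then $r_{s}$ would be a nilpotent endomorphism of degree zero, and it would give no splitting.

In general we must show that every morphism of nonpositive degree is explained by such splittings.
For quiver Hecke algebras, the decomposition theorem does this \cite{VV}.
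Here the corresponding map would contract modifications of a bundle at the single point $z=0$.
A modification can often be moved to a nearby point, where it is no longer contracted.
For this reason we cannot apply the decomposition theorem directly.

\subsection{Main results}
Let $(G,N)$ be a quiver gauge theory.
It is \emph{good} if every nontrivial monopole operator has degree at least two (\S\ref{sec:gauge}).
Let $\cC$ be its extended Coulomb branch category.
The objects are Iwahori-stable lattices, and the morphisms are Borel--Moore homology classes (\S\ref{sec:cat}).

\begin{thm}\label{thm:pos}
Suppose that $(G,N)$ is good.
Each indecomposable graded summand of an object of $\cC$ has a unique shift whose graded multiplicity in every object is invariant under $q\mapsto q^{-1}$.
For two summands $P,P'$ normalized in this way,
\[
\Hom^{<0}(P,P')=0,\qquad
\Hom^{0}(P,P')=\begin{cases}\bC,&P\cong P',\\0,&P\not\cong P'.\end{cases}
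\]
\end{thm}

The quiver is arbitrary, and no resolution is assumed to exist.
When the partial resolution of the Coulomb branch attached to a flavor cocharacter is smooth, we call it a \emph{BFN resolution}.

\begin{thm}\label{thm:koszul}
Let $\widetilde{\cM}$ be a BFN resolution of the Coulomb branch of a good quiver gauge theory, and let $\cE$ be any of Webster's tilting bundles on it.
Then $\End(\cE)$ has a Koszul grading that extends the conical grading of its center.
\end{thm}

\begin{cor}\label{cor:slices}
Let $\la_{1},\dots,\la_{l}$ be minuscule coweights of a group of type $A$, $D$ or $E$, and let $\mu\leq\la=\sum\la_{i}$ be dominant.
The convolution resolution of the slice $\overline{\cW}{}^{\la}_{\mu}$ has a tilting bundle whose endomorphism algebra is Koszul.
\end{cor}

We do not treat slices of non-simply-laced type.
Nor do we compare the normalization in Theorem~\ref{thm:pos} with the bar involution that Hikita defines through stable envelopes.

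The proof replaces the formal disc by $\bP^{1}$ and contracts modifications at all points, which gives a projective morphism (\S\ref{sec:model}).
Its convolution algebra is larger than the one we want in two ways.
First, it contains modifications away from $0$.
A support theorem shows that these are not needed to produce its idempotents (\S\ref{sec:supp}).
Second, it contains the cohomology of the stack of bundles.
The additional generators act on the local algebra by derivations of positive degree, so they are not needed either (\S\ref{sec:comp}).
This proves Theorem~\ref{thm:pos}.
Theorem~\ref{thm:koszul} then follows by an argument of Kaledin, recorded in \cite[\S5.5]{BM}.

Several of these steps have precedents.
Quasimap spaces serve as models for arc spaces in \cite{BNS}, and Coulomb branch algebras act on their homology in \cite{HKW}.
Our dimension estimate is of the kind Kuznetsov used to prove that Laumon's resolution is small \cite{Kuz}.
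Support theorems for maps whose fibres are products of affine Springer fibres go back to Ng\^o \cite{Ngo}.
Commutators of Hecke operators with tautological classes appear in Yun's global Springer theory \cite{Yun}.

\section{Preliminaries}

\subsection{Quiver gauge theories}\label{sec:gauge}
Fix a finite quiver, possibly with loops and multiple arrows.
At each vertex take vector spaces $V_{i},W_{i}$ of dimensions $v_{i},w_{i}$, with $v\neq0$.
Put
\[
G=\prod_{i}\GL(V_{i}),\quad H=\prod_{i}\SL(V_{i}),\quad
N=\bigoplus_{i\to j}\Hom(V_{i},V_{j})\oplus\bigoplus_{i}\Hom(V_{i},W_{i}).
\]
For a cocharacter $\la$ of the diagonal torus of $G$, set
\[
\Delta(\la)=\sum_{\chi}|\chi(\la)|-\sum_{\alpha}|\alpha(\la)|.
\]
Here $\chi$ runs over the weights of $N$, with multiplicity, and $\alpha$ runs over all roots.
This is the degree of the monopole operator of charge $\la$, in the grading where the Poisson bracket has degree $-2$.
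The theory is \emph{good} if $\Delta(\la)\geq2$ for all $\la\neq0$.
We assume this until the proof of Corollary~\ref{cor:slices}.

Suppose that $\la$ has $s_{i}$ entries equal to $1$ at the vertex $i$, and that all its other entries are $0$.
Then $\Delta(\la)=a(s)+b(s)$, where
\begin{align*}
a(s)&=\sum_{i\to j}s_{i}(v_{j}-s_{j})+\sum_{i}s_{i}w_{i}-\sum_{i}s_{i}(v_{i}-s_{i}),\\
b(s)&=\sum_{i\to j}(v_{i}-s_{i})s_{j}-\sum_{i}s_{i}(v_{i}-s_{i}).
\end{align*}
Up to sign, every weight and every root is a coordinate or a difference of two coordinates.
Hence, for arbitrary $\la$,
\begin{equation}\label{eq:layers}
\Delta(\la)=\sum_{k\geq1}\bigl(\Delta(\mathbf{1}_{\la\geq k})+\Delta(\mathbf{1}_{\la\leq-k})\bigr),
\end{equation}
where $\mathbf{1}$ denotes the indicator vector of a set of entries.

\begin{lem}\label{lem:good}
\begin{enumerate}
\item Every nonzero cocharacter $\la$ of $H$ has $\Delta(\la)\geq4$.
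\item There is a nonconstant homogeneous $f\in\bC[N]^{H}$ such that $N_{f}=\{f\neq0\}$ is a principal $H$-bundle over $\Spec\bC[N_{f}]^{H}$.
\end{enumerate}
\end{lem}

\begin{proof}
A nonzero cocharacter of $H$ has entries of both signs, so (1) follows from \eqref{eq:layers}.

Suppose that $g\neq1$ fixes $x\in N$.
Then $g-1$ is an endomorphism of the quiver representation $x$.
Its image is a subrepresentation of some dimension $s\neq0$, and it is killed by the maps to the $W_{i}$.
Its kernel is a subrepresentation of dimension $v-s$.
Counting parameters over products of Grassmannians shows that the points having subrepresentations of these two kinds form subsets of codimension at least $a(s)$ and $b(s)$ respectively.
One of these numbers is positive, so the generic stabilizer is trivial.

Since $H$ is semisimple, its generic orbit is closed \cite{Pop}.
The union of the closed orbits with trivial stabilizer is then a nonempty saturated open cone, and it is a principal bundle over its quotient \cite{Lun}.
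Choose $f$ vanishing on its complement.
\end{proof}

\subsection{The category of lattices}\label{sec:cat}
We recall the construction of \cite{BFN1} in the extended form of \cite{Web0}.
Let $K=\bC((z))$ and $O=\bC[[z]]$.
Let $I\subset G_{O}$ be the standard Iwahori subgroup, and put $\Fl=G_{K}/I$.
A \emph{lattice} is an $I$-stable subspace $M=\bigoplus z^{n_{j}}Oe_{j}$ of $N_{K}$, where the $e_{j}$ are the matrix units of $N$.
For lattices $M,M'$, put
\[
\cR=\cR(M,M')=\{(gI,x)\in\Fl\times N_{K}\mid x\in M\cap gM'\}.
\]
The morphisms from $M'$ to $M$ in $\cC$ are the equivariant Borel--Moore homology classes in $H^{I}_{*}(\cR)$.
They compose by convolution.

Let $w$ lie in the extended affine Weyl group, and let $r_{w}$ be the class of the closure of the part of $\cR$ over the Schubert cell of $w$.
The $r_{w}$ form a basis over $H^{*}_{I}(\mathrm{pt})$.
The grading is given by the usual grading of $H^{*}_{I}(\mathrm{pt})$ and by
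\begin{equation}\label{eq:deg}
\deg r_{w}=\dim\frac{M}{M\cap wM'}+\dim\frac{wM'}{M\cap wM'}-2\ell(w).
\end{equation}
If $w$ has translation part $\la$, this differs from $\Delta(\la)$ by a bounded amount.
The function $\Delta$ is positive and linear on the cones of a rational fan.
So each morphism space is bounded below and finite-dimensional in every degree.
In particular, objects decompose uniquely into indecomposables once we adjoin graded summands and shifts.
The Coulomb branch algebra $\cA$ acts centrally on $\cC$, compatibly with the gradings.

We need two variants.
The subcategory $\cC^{\circ}\subset\cC$ uses only the neutral component of $\Fl$.
The category $\cC_{\hbar}$ is defined with $H$ in place of $G$, and with additional equivariance for loop rotation.
Its morphism spaces are free over $S=\bC[\mathfrak{t}][\hbar]$, where $\mathfrak{t}$ is the Cartan subalgebra of $H$.
The first Chern classes $\zeta_{i}$ of the $V_{i}$ are central of degree two in $\cC^{\circ}$, and
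\begin{equation}\label{eq:red}
\cC^{\circ}/(\zeta_{i})=\cC_{\hbar}/(\hbar).
\end{equation}

The category $\cC_{\hbar}$ acts by convolution on the equivariant cohomology of its objects, which is a copy of $S$ for each lattice.
By localization, $r_{w}$ acts as $\sum_{u\leq w}c_{u}u$ for rational functions $c_{u}$.
The leading coefficient $c_{w}$ is the product of the weights of $M/(M\cap wM')$ divided by the product of the weights of the Schubert cell.
It is nonzero if $M\subset zN_{O}$.
Distinct elements $u$ act by distinct automorphisms of $S$.
Thus this \emph{polynomial representation} is faithful on lattices contained in $zN_{O}$.

\subsection{Derivations}
The following lemma will remove the tautological classes.

\begin{lem}\label{lem:der}
Let $A$ be a graded algebra that is bounded below and finite-dimensional in each degree.
Let $\psi\colon A\to B=\prod_{a}\End(U_{a})$ be a unital graded homomorphism, where the $U_{a}$ are finitely many finite-dimensional graded vector spaces.
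Suppose that $B$ is generated by $\psi(A)$ and by homogeneous elements $h$ of positive degree.
Suppose also that for each such $h$ there is a derivation $D_{h}$ of $A$, of the same degree, with
\[
[h,\psi(x)]=\psi(D_{h}x)\qquad(x\in A).
\]
Then $\psi$ is surjective.
\end{lem}

\begin{proof}
Choose $c\geq0$ with $A=A_{\geq-c}$.
The ideal $\mathfrak{a}_{e}$ generated by $A_{\geq e}$ has finite codimension and lies in $A_{\geq e-2c}$.
For $e>2c$ it kills every finite-dimensional graded simple module.
Let $J$ be the intersection of the annihilators of these modules.
Then $A/J$ is finite-dimensional and semisimple, and each $\mathfrak{a}_{e}$ contains a power of $J$.

We claim that each $D=D_{h}$ preserves $J$.
For large $k$, the ideal $J^{k}$ lies in high degrees, so $D^{k}(J^{k})\subset J$.
By the Leibniz rule,
\[
D^{k}(x_{1}\cdots x_{k})\equiv k!\,D(x_{1})\cdots D(x_{k})\pmod J\qquad(x_{i}\in J).
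\]
Thus $(J+DJ)/J$ is a nilpotent ideal of $A/J$, and it vanishes.

It follows that $JU_{a}$ is a $B$-submodule of $U_{a}$.
It is proper, so it is zero, and $\psi$ factors through $A/J$.
On $A/J$ we have $D_{h}=[b_{h},-]$ for an element $b_{h}$ of the same degree as $h$.
The operators $h-\psi(b_{h})$ commute with $\psi(A)$.
Hence the sum of their images in $U_{a}$ is a $B$-submodule.
It misses the lowest degree of $U_{a}$, so it is zero.
Therefore $h=\psi(b_{h})$ for every $h$.
\end{proof}

\subsection{Convolution algebras}\label{sec:conv}
Let $\pi\colon X\to Y$ be a projective morphism of quasi-projective varieties, with $X$ smooth.
Put $\cF=\pi_{*}\bC[\dim X]$, with the shift taken on each component.
By \cite[\S8.6]{CG}, the convolution algebra is
\[
E=H^{\mathrm{BM}}_{*}(X\times_{Y}X)=\Ext^{*}(\cF,\cF).
\]
The decomposition theorem \cite{BBD} gives $\cF=\bigoplus_{a}\IC_{a}\otimes U_{a}$, where the $\IC_{a}$ are distinct simple perverse sheaves.
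Their supports are called the \emph{supports} of $\pi$.
By relative hard Lefschetz, the part of $U_{a}$ coming from each component of $X$ has graded dimension invariant under $q\mapsto q^{-1}$.
There is a graded surjection with nilpotent kernel
\[
E\longrightarrow\overline{E}=\prod_{a}\End(U_{a}).
\]

The group $H^{\mathrm{BM}}_{i}$ of a variety has weights at least $-i$.
We call the classes in $W_{-i}H^{\mathrm{BM}}_{i}$ \emph{pure}.
By the long exact sequence, a pure class on an open subset extends to a pure class on the whole variety.

\begin{lem}\label{lem:pure}
Let $R\subset X\times_{Y}X$ be closed.
Suppose that every support $Z$ has a dense open subset $Z^{\circ}$ over which $R$ is the whole fibre product.
Then the images of the pure classes on $R$ span $\overline{E}$.
\end{lem}

\begin{proof}
Let $\overline{E}_{Z}$ be the product of the factors with support $Z$.
We show by induction on $\dim Z$ that it lies in the span.
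Write $i\colon Z\to Y$ for the inclusion.

A homogeneous element of $\overline{E}_{Z}$ defines an endomorphism of the summand of $\cF$ with strict support $Z$.
It therefore comes from a class
\[
\xi\in\Ext^{*}(i^{*}\cF,i^{!}\cF)=H^{\mathrm{BM}}_{*}(X_{Z}\times_{Z}X_{Z}).
\]
The decomposition by perverse degree and strict support holds for Hodge modules \cite{Sai}.
Homomorphisms between the perverse sheaves underlying two pure Hodge modules form a pure Hodge structure, whose weight is the difference of their weights.
So $\xi$ can be taken pure.

Restrict $\xi$ to the part over $Z^{\circ}$, and extend the result to a pure class $\xi'$ on $R_{Z}$.
The difference $\xi-\xi'$ is supported over $Z\smallsetminus Z^{\circ}$.
Its image in $\overline{E}$ thus lies in the factors with smaller support, and the induction applies.
\end{proof}

\section{A global model}
Throughout this section we fix a finite set of lattices contained in $zN_{O}$.
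Let $\cH$ be the endomorphism algebra of their direct sum in $\cC_{\hbar}$.
In this section $I$ and $\Fl$ refer to the group $H$.
Let $f$ be as in Lemma~\ref{lem:good}, and let $e$ be its degree.

\subsection{Local estimates}
For $x\in N_{O}$, consider the affine Springer fibre
\[
F(x)=\{gH_{O}\in\Gr_{H}\mid x\in gN_{O}\}.
\]
It always contains the base point.
A subset of $N_{O}$ defined by a constructible condition on finite jets has a well-defined codimension.

\begin{lem}\label{lem:local}
Fix $m\geq1$.
\begin{enumerate}
\item The set $\{x\in N_{O}\mid\val f(x)>m\}$ has codimension at least $m/e$.
\item The fibres $F(x)$ with $\val f(x)\leq m$ all lie in one finite union of $H_{O}$-orbits.
\item For $\delta\geq0$, the set
\[
\Sigma_{\delta}=\{x\in N_{O}\mid\val f(x)\leq m,\ F(x)\text{ is not a point},\ \dim F(x)\geq\delta\}
\]
has codimension at least $\delta+2$.
\end{enumerate}
\end{lem}

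\begin{proof}
(1) Choose linear coordinates in which $f$ is monic of degree $e$ in $x_{1}$, and fix the other coordinates.
If $\val f>m$, then $\val(x_{1}-\xi)>m/e$ for one of the $e$ roots $\xi$ in an algebraic closure of $K$.
This leaves at most $e$ possibilities for the first $\lceil m/e\rceil$ coefficients of $x_{1}$.

(2) The action map $H\times N_{f}\to N_{f}\times N_{f}$ is a closed embedding.
So each matrix entry of $g$ equals $p(x,g^{-1}x)/f(x)^{a}$ for a fixed polynomial $p$ and a fixed integer $a$.
If $x$ and $g^{-1}x$ lie in $N_{O}$, this entry has valuation at least $-am$.

(3) By (2), membership in $\Sigma_{\delta}$ is a constructible condition on a finite jet.
The pairs $(gH_{O},x)\in\Gr^{\la}\times N_{O}$ with $x\in gN_{O}$ form a vector bundle over $\Gr^{\la}$.
Its dimension relative to $N_{O}$ is
\[
\tfrac12\sum_{\alpha}|\alpha(\la)|-\sum_{\chi}\max(0,\chi(\la))=-\tfrac12\Delta(\la),
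\]
because $\sum\chi(\la)=0$ for a cocharacter of $H$.
For $\la\neq0$ this is at most $-2$, by Lemma~\ref{lem:good}.
Over $\Sigma_{\delta}$, the union of these bundles with $\la\neq0$ has nonempty fibres of dimension at least $\delta$.
\end{proof}

\subsection{The construction}\label{sec:model}
Let $\Bun$ be the stack of $H$-bundles $\cP$ on $\bP^{1}$ with a Borel reduction at $0$.
It is smooth and connected.
Fix an integer $n$.
For each of our lattices $M$, let $\mathfrak{X}_{M}$ be the stack of pairs $(\cP,s)$, where $\cP\in\Bun$ and $s$ is a section of $N_{\cP}(n\cdot\infty)$ whose germ at $0$ lies in $M$.
The last condition makes sense because $M$ is $I$-stable.

Choose homogeneous generators $f_{1}=f,f_{2},\dots,f_{r}$ of $\bC[N]^{H}$.
Evaluating them on $s$ gives a map
\[
\pi\colon\bigsqcup_{M}\mathfrak{X}_{M}\longrightarrow\bA=\bigoplus_{j}H^{0}\bigl(\bP^{1},\cO(n\deg f_{j})\bigr).
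\]
We write $y=(y_{1},\dots,y_{r})$ for a point of $\bA$.

\begin{lem}\label{lem:proper}
Over $\{y_{1}\neq0\}$, the map $\pi$ is a projective morphism of schemes.
The reduced fibre through $(\cP,s)$ is
\begin{equation}\label{eq:fibre}
F_{0}\times\prod_{t\neq0}F_{t}.
\end{equation}
Here $F_{0}=\bigsqcup_{M}\{gI\in\Fl\mid s_{0}\in gM\}$ and $F_{t}=F(s_{t})$, where $s_{t}$ is the germ of $s$ at $t$ in a local trivialization.
The factor $F_{t}$ is a point unless $y_{1}(t)=0$.
\end{lem}

\begin{proof}
The argument is the usual one for quasimaps; compare \cite{CKM}.
By Lemma~\ref{lem:good}, the point $y$ determines $(\cP,s)$ up to unique isomorphism away from the zeros of $y_{1}$.
So there are no nontrivial automorphisms, and gluing at these zeros gives \eqref{eq:fibre}.

The bundle associated with $V_{i}$ on the affine variety $N_{f}/H$ is globally generated.
Hence there are finitely many homogeneous $H$-equivariant polynomial maps $N\to V_{i}$ whose values span $V_{i}$ at each point of $N_{f}$.
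Applying them to $s$ bounds from below the degrees of the line bundle summands of $(V_{i})_{\cP}$.
This bundle has degree zero, so the source of $\pi$ is of finite type over $\{y_{1}\neq0\}$.

For the valuative criterion, suppose that $y$ is given over a discrete valuation ring and $(\cP,s)$ over its fraction field.
Then $(\cP,s)$ is determined on the union of the generic fibre and the locus $y_{1}\neq0$.
This union is the complement of finitely many points in a regular surface.
The vector bundles, the trivializations of their determinants, and the section all extend uniquely.
So does the flag at $0$, and the lattice condition is closed.
Thus $\pi$ is proper.

Finally, there is a line bundle on $\Bun$ that restricts to an ample bundle on each product \eqref{eq:fibre}.
It is a suitable product of determinants of cohomology and of line bundles defined by the flag at $0$.
So $\pi$ is projective.
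\end{proof}

Given integers $m$ and $b$, let $Y\subset\bA$ consist of the points $y$ with the following two properties.
\begin{enumerate}
\item[(a)] The section $y_{1}$ is nonzero, and each of its zeros on $\bP^{1}$ has order at most $m$.
\item[(b)] For every $(\cP,s)$ over $y$, the line bundle summands of all $(V_{i})_{\cP}$ have degrees in $[-b,b]$.
\end{enumerate}
The set $Y$ is open, by properness.
Put $X=\bigsqcup X_{M}=\pi^{-1}(Y)$.

Let $\Pi_{M}$ be the space of polynomials $s\in N[z]\cap M$ of degree at most $n$.
These are the allowed sections for the trivial bundle.
Let $\Pi_{M}^{\circ}\subset\Pi_{M}$ be the open subset where $\pi(s)\in Y$.
We also fix the coordinate $u=1/z$ and a trivialization of $\cO(1)$ on $C=\bP^{1}\smallsetminus\{0\}$.

\begin{lem}\label{lem:param}
For every $D$ there are $m$ and $b$ such that, for any given $k$ and all sufficiently large $n$, the following hold.
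\begin{enumerate}
\item The variety $X_{M}$ is smooth.
The maps taking $k$-jets at $0$ and at a variable point of $C$,
\[
X_{M}\to[(M/z^{k}M)/I_{k}],\qquad X\times C\to[(N_{O}/z^{k}N_{O})/H(O/z^{k})],
\]
are smooth.
Here $I_{k}$ is a finite-dimensional quotient of $I$ through which the action factors.
\item The complement of $\Pi_{M}^{\circ}$ in $\Pi_{M}$ has codimension greater than $D$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For fixed $b$ and $k$ and large $n$, the relevant bundles have no $H^{1}$, even after we impose the vanishing of the jet.
So $X_{M}$ is open in a vector bundle over an open part of $\Bun$.
The jet maps are linear and surjective on the fibres of this bundle.

(2) Choose $m$ so that $m/e$ exceeds $D+1+\dim N_{O}/M$ for all our lattices.
For large $n$, any fixed number of jets of fixed order can be prescribed independently.
By Lemma~\ref{lem:local}(1), condition (a) then fails in codimension greater than $D$.

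By Lemma~\ref{lem:local}(3), having $s_{t}\in\Sigma_{0}$ at $D+1$ given points of $C$ has codimension at least $2(D+1)$.
Having this at some $D+1$ points therefore has codimension at least $D+1$.

For every remaining $s$, each bundle in the fibre \eqref{eq:fibre} is a modification of the trivial bundle at no more than $D+1$ points, including $0$.
These modifications are bounded in terms of $m$ by Lemma~\ref{lem:local}(2).
So (b) holds for some $b$ independent of $n$.
\end{proof}

We choose the parameters in the order $D$, $m$, $b$, $k$, $n$.
By Lemma~\ref{lem:local}(2), only finitely many Schubert cells occur in \eqref{eq:fibre}, and this finite set depends only on $m$.
We take $k>m$ so large that all conditions and convolutions involving these cells are defined on $k$-jets.

\subsection{Supports}\label{sec:supp}

\begin{lem}\label{lem:supp}
Let $Z$ be a support of $\pi\colon X\to Y$.
At a general point of $Z$, every factor $F_{t}$ with $t\neq0$ is a point.
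\end{lem}

\begin{proof}
Suppose not.
Choose a general $y\in Z$ and a point $t\in C$ for which $F_{t}$ is not a point.
Let $\delta=\dim F_{t}$, and let $\nu\geq1$ be the order of $y_{1}$ at $t$.
Since $y$ is general, this zero moves holomorphically as $y$ moves in $Z$.
It keeps the order $\nu$, and its factor in \eqref{eq:fibre} keeps the dimension $\delta$ and is never a point.

The derivative $d^{\nu-1}y_{1}/du^{\nu-1}$ has a simple zero at $t$.
Following this simple zero defines a holomorphic function $\tau\colon U\to C$ on an analytic neighborhood $U$ of $y$ in $Y$.
On $Z\cap U$, it is the moving zero above.

Let $J\subset N_{O}/z^{k}N_{O}$ be the locus where the coefficient of $z^{\nu-1}$ in $f(x)$ vanishes and the coefficient of $z^{\nu}$ does not.
The preimage of $J$ in $X\times C$ is smooth over $[J/H(O/z^{k})]$ by Lemma~\ref{lem:param}.
It is also \'etale over $X$, since it parametrizes simple zeros.
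Taking the jet at $\tau$ therefore gives a submersion
\[
\rho\colon\pi^{-1}(U)\longrightarrow[J/H(O/z^{k})].
\]
Along the image of $\rho$, the variety $J$ is a smooth hypersurface in the jet space.
We shrink $J$ so that this holds everywhere.

Let $\Sigma$ be the closure of $\Sigma_{\delta}\cap J$ in $J$.
Its codimension in $J$ is at least $\delta+1$, by Lemma~\ref{lem:local}(3).
Hence the complex $\Gamma_{\Sigma}\bC$ of derived sections with support in $\Sigma$ lies in degrees at least $2\delta+2$.
By construction, $\pi^{-1}(Z\cap U)\subset\rho^{-1}(\Sigma)$.
Since $\rho$ is a submersion, the natural map $\Gamma_{Z}\pi_{*}\bC\to\pi_{*}\bC$ factors over $U$ through
\begin{equation}\label{eq:factor}
\pi_{*}\rho^{*}\Gamma_{\Sigma}\bC\longrightarrow\pi_{*}\bC.
\end{equation}

Write $\pi^{-1}(y)=F'\times F_{t}$.
The restriction of $\rho$ to this fibre factors through $F_{t}$.
By proper base change and the K\"unneth formula, the stalk of \eqref{eq:factor} at $y$ is the identity of $H^{*}(F')$ tensored with
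\[
H^{*}(F_{t},\rho^{*}\Gamma_{\Sigma}\bC)\longrightarrow H^{*}(F_{t}).
\]
The source lies in degrees at least $2\delta+2$ and the target in degrees at most $2\delta$, so this map is zero.

But $\pi_{*}\bC$ has a summand supported on $Z$ with nonzero stalk at $y$.
On that summand, $\Gamma_{Z}\to\mathrm{id}$ is an isomorphism.
This is a contradiction.
\end{proof}

\subsection{Comparison with the local algebra}\label{sec:comp}
The construction is equivariant for the rotation of $\bP^{1}$.
To take this action into account while working with varieties, set
\[
\bX=X\times^{\Cx}(\bC^{D+1}\smallsetminus0),\qquad\bY=Y\times^{\Cx}(\bC^{D+1}\smallsetminus0).
\]
Let $\cF$, $E$ and $\overline{E}$ be attached to $\bX\to\bY$ as in \S\ref{sec:conv}.
Locally over $\bP^{D}$ this map is a product with $\pi$, so Lemma~\ref{lem:supp} applies to it.

Let $\bR\subset\bX\times_{\bY}\bX$ consist of the pairs that differ only by a modification at $0$.
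It is proper over $\bX$, so it is closed.
Under either projection $p_{1},p_{2}$, it is the base change of the local correspondence $[\cR/(I\rtimes\Cx)]$ along the map taking the germ at $0$.
Restricting classes to the open set $\{\val f\leq m\}$ of $\cR$ and pulling them back gives
\[
\phi\colon\cH\longrightarrow H^{\mathrm{BM}}_{*}(\bR)\longrightarrow E.
\]

\begin{lem}\label{lem:inj}
The map $\phi$ is a homomorphism of graded algebras.
For any given $c$, it is injective in degrees at most $c$ if $D$ is large enough.
\end{lem}

\begin{proof}
The condition $\val f\leq m$ is preserved by the correspondence $\cR$, so restriction to it respects convolution.
After this restriction, convolution is defined on finite jets by pullback with supports and proper pushforward.
Both operations commute with the smooth base change of Lemma~\ref{lem:param}(1).
So $\phi$ is a homomorphism.
For the same reason, the pullback
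\begin{equation}\label{eq:poly}
\bigoplus_{M}S\longrightarrow H^{*}(\bX)
\end{equation}
intertwines the polynomial representation of $\cH$ with the action of $E$.

Let $\bR_{w}\subset\bX_{M}\times\bX_{M'}$ be the part of $\bR$ where the relative position at $0$ is $w$.
When it is nonempty, it has dimension
\[
\dim\bX_{M}+\ell(w)-\dim\frac{M}{M\cap wM'}
=\dim\bX_{M'}+\ell(w)-\dim\frac{wM'}{M\cap wM'}.
\]
Comparison with \eqref{eq:deg} shows that $\phi$ preserves degrees.

The locus in $\bX_{M}$ where the bundle is trivial is
\[
\bigl(\Pi_{M}^{\circ}\times(\bC^{D+1}\smallsetminus0)\bigr)/(B_{H}\times\Cx),
\]
where $B_{H}$ is the Borel subgroup of $H$.
By Lemma~\ref{lem:param}(2), its cohomology agrees with $S$ in degrees at most $2D$.
So \eqref{eq:poly} is injective in these degrees.

The space $\cH_{\leq c}$ is finite-dimensional and acts faithfully on $\bigoplus S$.
Hence, for large $D$, each of its nonzero elements sends some polynomial to a nonzero polynomial of degree at most $2D$.
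Such an element is not killed by $\phi$.
\end{proof}

\begin{lem}\label{lem:surj}
The composite $\cH\to E\to\overline{E}$ is surjective.
\end{lem}

\begin{proof}
By Lemmas~\ref{lem:pure} and~\ref{lem:supp}, the algebra $\overline{E}$ is spanned by pure classes on $\bR$.
We first describe these classes.

The stack of pairs of bundles in relative position $w$ at $0$ is an affine space bundle over $\Bun$.
Over the part allowed by (b), the sections belonging to both lattices form a vector bundle.
Thus $\bR_{w}$ is obtained from $[\Bun/\Cx]$ by passing to affine space bundles and open substacks.
Each of these operations is surjective on the lowest weight part of the cohomology of a smooth stack.
So every pure class on $\bR_{w}$ has the form $p_{1}^{*}h\cap[\bR_{w}]$ with $h\in H^{*}_{\Cx}(\Bun)$.

The class $\phi(r_{w})$ is supported on the strata indexed by $w'\leq w$, and it restricts to $[\bR_{w}]$.
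By induction on the Bruhat order, the pure classes on $\bR$ are spanned by the classes $p_{1}^{*}h\cap\phi(r_{w})$.
In $E$ these are the products $h\,\phi(r_{w})$, where $h$ is regarded as a class on the diagonal.

By Atiyah and Bott \cite{AB}, the cohomology of $\Bun$ is even.
Moreover, $H^{*}_{\Cx}(\Bun)$ is generated by $S$ and the classes
\[
h_{\kappa}=\int_{\bP^{1}}\kappa(\cP),
\]
where $\kappa$ runs over the nonconstant homogeneous Weyl-invariant polynomials on $\mathfrak{t}$.
Since $H$ is semisimple, there are no linear invariants.
So every $h_{\kappa}$ has positive degree.
We have now shown that $\overline{E}$ is generated by the images of $\cH$ and of the $h_{\kappa}$.

It remains to compute commutators.
Localization on $\bP^{1}$ gives
\[
\hbar\,h_{\kappa}=\kappa(\cP_{0})-\kappa(\cP_{\infty}),
\]
for the appropriate sign of $\hbar$.
A modification at $0$ does not change $\cP_{\infty}$.
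So on the stack of pairs of bundles that differ by a bounded modification at $0$, we have
\begin{equation}\label{eq:comm}
\hbar\,(p_{1}^{*}h_{\kappa}-p_{2}^{*}h_{\kappa})=p_{1}^{*}\kappa-p_{2}^{*}\kappa.
\end{equation}

The right side is pulled back from $H^{*}_{I\rtimes\Cx}(\Fl)$.
Its value at a torus-fixed point has the form $\kappa(x)-\kappa(x+\hbar\la)$.
Hence it vanishes in $H^{*}_{I}(\Fl)$, and it equals $\hbar\gamma_{\kappa}$ for a class $\gamma_{\kappa}\in H^{*}_{I\rtimes\Cx}(\Fl)$.

The stack of pairs is a bundle over $\Bun$ whose fibre is a closed finite union of Schubert cells.
Its cohomology is even, so its equivariant cohomology is free over $\bC[\hbar]$.
We may therefore cancel $\hbar$ in \eqref{eq:comm} before pulling back to $\bR$.
This gives
\[
[h_{\kappa},\phi(x)]=\phi(\gamma_{\kappa}\cap x)\qquad(x\in\cH).
\]
The operator $x\mapsto\gamma_{\kappa}\cap x$ equals $\hbar^{-1}[\kappa,x]$, so it is a derivation of $\cH$.
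Lemma~\ref{lem:der} now applies.
\end{proof}

\section{Koszulity}

\subsection{Positivity}

\begin{lem}\label{lem:posH}
The conclusions of Theorem~\ref{thm:pos} hold for the full subcategory of $\cC_{\hbar}$ on any finite set of lattices contained in $zN_{O}$.
\end{lem}

\begin{proof}
Choose $c\geq0$ with $\cH=\cH_{\geq-c}$.
Construct the global model so that $\phi$ is injective in degrees at most $c$.
By Lemma~\ref{lem:surj}, each $\End(U_{a})$ lies in degrees at least $-c$.
Since the grading of $U_{a}$ is symmetric, $U_{a}$ lies in degrees between $-c/2$ and $c/2$.

Decompose the identity of each lattice into orthogonal primitive idempotents $\epsilon$ of degree zero.
The image of $\epsilon$ in $\overline{E}$ is nonzero, because $\phi(\epsilon)\neq0$ and the kernel of $E\to\overline{E}$ is nilpotent.
This image is primitive, because $\epsilon\overline{E}_{0}\epsilon$ is a quotient of the local ring $\epsilon\cH_{0}\epsilon$.
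So $\phi(\epsilon)\cF$ is a simple perverse sheaf shifted by at most $c/2$.

Shift the summand $P$ defined by $\epsilon$ so that it corresponds to an unshifted perverse sheaf $\IC_{P}$.
A morphism of degree $j\leq0$ between two such summands is an element of $\cH$ of degree at most $c$.
We therefore have injections
\[
\Hom^{j}(P,P')\hookrightarrow\Ext^{j}(\IC_{P},\IC_{P'})\qquad(j\leq0).
\]
The target vanishes unless $j=0$ and $\IC_{P}\cong\IC_{P'}$, and in that case it is $\bC$.

If $\IC_{P}\cong\IC_{P'}$, then Lemma~\ref{lem:surj} supplies degree zero maps $P\to P'\to P$ with nonzero composite.
Hence $P\cong P'$.
It follows that the graded multiplicity of $P$ in $M$ equals that of $\IC_{P}$ in the pushforward from $\bX_{M}$.
This multiplicity is invariant under $q\mapsto q^{-1}$.
At most one shift of a nonzero Laurent polynomial has that property, so the normalization is unique.
\end{proof}

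\begin{proof}[Proof of Theorem~\ref{thm:pos}]
Both quotients in \eqref{eq:red} are taken by central polynomial variables of positive degree, over which the morphism spaces are free.
Such a quotient has nilpotent kernel on degree zero endomorphisms.
It therefore induces a bijection on indecomposable graded summands and preserves their multiplicities.
The Hilbert series of the morphism spaces change by a power of $1-q^{2}$, which does not affect the conclusions of the theorem.

Multiplication by $z$ is an automorphism of $\cC^{\circ}$, and a power of it moves any finite set of lattices into $zN_{O}$.
So Lemma~\ref{lem:posH} proves the theorem for every finite set of objects of $\cC^{\circ}$.
By uniqueness, the normalizations for different finite sets agree.
This proves the theorem for $\cC^{\circ}$.

Let $\Omega\cong\pi_{1}(G)$ be the group of length zero elements of the extended affine Weyl group.
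For $\omega\in\Omega$, the class $r_{\omega}$ is an isomorphism $M\to\omega M$ of degree zero.
Conjugation by these classes gives an action of $\Omega$ on $\cC^{\circ}$.
It permutes the lattices, and hence the normalized summands.
We have
\[
\Hom_{\cC}(P,P')=\bigoplus_{\omega\in\Omega}\Hom_{\cC^{\circ}}(\omega P,P').
\]
This space vanishes in negative degrees.
Its dimension in degree zero is the number of $\omega$ with $\omega P\cong P'$ in $\cC^{\circ}$.

That dimension is finite and $\Omega$ is torsion-free, so $\Omega$ acts freely on isomorphism classes of normalized summands.
Thus each $P$ remains indecomposable in $\cC$, and the degree zero morphisms are as stated.
The multiplicity of $P$ in $\cC$ is the sum of the multiplicities of the $\omega P$ in $\cC^{\circ}$.
It is therefore invariant under $q\mapsto q^{-1}$.
\end{proof}

\subsection{Tilting bundles}
We use Webster's construction in the following form.

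\begin{thm}[\cite{Web1,Web2}]\label{thm:web}
Let $\widetilde{\cM}\to\Spec\cA$ be a BFN resolution.
For a generic choice of flavor parameter there is a tilting bundle $\cE$ on $\widetilde{\cM}$ such that $\End(\cE)$ is isomorphic, as an $\cA$-algebra, to the endomorphism algebra in $\cC$ of a finite direct sum of lattices.
\end{thm}

Webster allows the Iwahori subgroup to vary with the object.
The affine Weyl group identifies each of his objects with one for the standard Iwahori subgroup, that is, with a lattice in our sense.

\begin{proof}[Proof of Theorem~\ref{thm:koszul}]
Put $A=\End(\cE)$.
Decompose the lattices of Theorem~\ref{thm:web} into indecomposable summands, and shift each summand as in Theorem~\ref{thm:pos}.
This gives a grading $A=\bigoplus_{j\geq0}A_{j}$ in which $A_{0}$ is a product of matrix algebras.
The degrees of central elements are unchanged.

We finish with Kaledin's argument \cite[\S5.5]{BM}.
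Let $d=\dim\widetilde{\cM}$.
The ring $\cA$ is Gorenstein.
Its canonical module is generated by the top power of the symplectic form, which has degree $d$.
So $\Ext^{*}_{\cA}(\bC,\cA)$ is one-dimensional, in cohomological degree $d$ and internal degree $-d$.

The resolution is crepant and $\Ext^{>0}(\cE,\cE)=0$.
By Grothendieck duality, the trace pairing therefore gives an isomorphism of bimodules
\[
A\xrightarrow{\ \sim\ }R\Hom_{\cA}(A,\cA).
\]
The trace is the reduced trace of the matrix algebra $A\otimes_{\cA}\operatorname{Frac}\cA$.
It commutes with the action of $\Cx$ that defines the grading, so this isomorphism has degree zero.

Let $L$ be a simple $A_{0}$-module, regarded as an $A$-module in degree zero.
Then
\[
\Ext^{i}_{A}(L,A)=\Ext^{i}_{\cA}(L,\cA)
\]
vanishes for $i\neq d$, and it lies in internal degree $-d$ for $i=d$.

Let $Q_{\bullet}\to L$ be a minimal graded projective resolution.
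It is finite, since $\widetilde{\cM}$ is smooth and so $A$ has finite global dimension.
By the computation above, it has length $d$.
Minimality and the semisimplicity of $A_{0}$ imply that $Q_{i}$ is generated in degrees at least $i$.

The dual complex $\Hom_{A}(Q_{\bullet},A)$ is a minimal resolution of a right module concentrated in degree $-d$.
So $\Hom_{A}(Q_{i},A)$ is generated in degrees at least $-d+(d-i)=-i$.
Equivalently, $Q_{i}$ is generated in degrees at most $i$.
Hence $Q_{i}$ is generated in degree exactly $i$, and $A$ is Koszul.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:slices}]
Write $\la=\sum w_{i}\varpi_{i}$ and $\la-\mu=\sum v_{i}\alpha_{i}$.
Up to a diagram automorphism, the slice is the Coulomb branch of the Dynkin quiver with these dimension vectors \cite{BFN2}.
Its convolution resolution is a BFN resolution \cite{BFN3}.

Let $(\ ,\ )$ be the invariant form for which roots have square length two, and put $\beta=\sum s_{i}\alpha_{i}$.
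The formulas of \S\ref{sec:gauge} give
\[
a(s)+b(s)=(\mu,\beta)+(\beta,\beta).
\]
For $s\neq0$ this is at least two, because $\mu$ is dominant and the root lattice is even and positive definite.
By \eqref{eq:layers} the theory is good, so Theorem~\ref{thm:koszul} applies.
\end{proof}

\end{document}
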